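\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bo}{\overline{\omega}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\begin{abstract}
We study steady states of the three-dimensional kinetic wave equation driven by an isotropic source of any size and shape, supported at intermediate frequencies. By letting a damping term vanish, we construct a steady state in which all the injected mass flows to zero frequency and all the injected energy flows to infinite frequency.

We then prove that every isotropic state of this kind obeys the two Kolmogorov--Zakharov laws pointwise, up to absolute constants. If $Q$ and $P$ are the injection rates of mass and energy, the spectrum is comparable to $Q^{1/3}|v|^{-7/3}$ at low frequencies and to $P^{1/3}|v|^{-3}(\log|v|)^{-1/3}$ at high frequencies.

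The proof uses no linearization. It combines a positive representation of the fluxes with an entropy inequality which prevents the spectrum from concentrating on small sets.
\end{abstract}

\title[The dual cascade for the kinetic wave equation]{The Kolmogorov--Zakharov dual cascade\\ for the Kinetic Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
This paper concerns the forced three-dimensional kinetic wave equation
\begin{equation}\label{KWE}
\partial_t n+v\cdot\nabla_x n=\mathcal C[n]+\Phi .
\end{equation}
Here $n\ge0$ is the wave spectrum, $\Phi=\Phi(v)\ge 0$ is a given source, and
\begin{equation}\label{collision}
\begin{split}
\mathcal C[n]&=\int_{\R^9}\delta(\Sigma)\,\delta(\Omega)\,\big(n_2n_3(n+n_1)-nn_1(n_2+n_3)\big)\,dv_1dv_2dv_3,\\
\Sigma&=v+v_1-v_2-v_3,\qquad \Omega=|v|^2+|v_1|^2-|v_2|^2-|v_3|^2,
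\end{split}
\end{equation}
with $n_j=n(v_j)$. The equation describes weakly nonlinear random solutions of the cubic Schr\"odinger equation. Its space homogeneous version was derived by Y. Deng and Z. Hani \cite{DH}, and a version with forcing and damping by R. Grande and Z. Hani \cite{GH}.

Several regimes are understood when $\Phi=0$. The homogeneous equation is locally well-posed \cite{GIT}. I. Ampatzoglou and T. L\'eger \cite{AL} proved that small localized data give global strong solutions of \eqref{KWE} which propagate moments and scatter. M. Escobedo and A. Menegaki \cite{EM} proved that small homogeneous isotropic perturbations of the nonsingular Rayleigh--Jeans equilibria relax. For isotropic weak solutions of finite mass, condensation and the escape of energy to high frequencies were studied by M. Escobedo and J. Vel\'azquez \cite{EV}.

The main prediction of wave turbulence theory \cite{ZLF,Na} concerns another regime, in which a source maintains a permanent transfer between scales. Suppose that $\Phi$ acts at intermediate frequencies, and let
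\[
Q_\Phi=\int_{\R^3}\Phi\,dv,\qquad P_\Phi=\int_{\R^3}|v|^2\Phi\,dv
\]
be the rates at which it injects mass and energy. One expects a steady state, the \textit{dual cascade}, which carries the mass to $v=0$ and the energy to $|v|=\infty$. Away from the source its size should depend on $\Phi$ only through these two numbers. Dimensional analysis gives the Kolmogorov--Zakharov spectra $Q_\Phi^{1/3}|v|^{-7/3}$ for the inverse cascade of mass and $P_\Phi^{1/3}|v|^{-3}$ for the direct cascade of energy. The second one leads to a logarithmic divergence at low frequencies \cite{DNPZ}, so it has to be corrected. The factor $(\log|v|)^{-1/3}$ was predicted, and tested numerically, by Y. Zhu, B. Semisalov, G. Krstulovic and S. Nazarenko \cite{ZSKN}.

\subsection{Results obtained}
We establish this picture for isotropic steady states. Following \cite{AL}, we call $\int\delta(\Sigma)\delta(\Omega)\,n_1(n_2+n_3)\,dv_1dv_2dv_3$ the collision frequency of $n$.

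\begin{theorem}\label{main}
Let $\Phi\ge0$ be radial, continuous, compactly supported in $\R^3\setminus\{0\}$ and not identically zero.

{\rm(i)} There is a positive radial function $n\in C(\R^3\setminus\{0\})$ such that
\begin{equation}\label{steady}
\mathcal C[n]+\Phi=0\ \text{ on }\R^3\setminus\{0\},\qquad \int_{|v|\le r}n\,dv=o(r^{2/3})\ \text{ as }r\to\infty,
\end{equation}
and each term of \eqref{collision} converges absolutely. It is a limit of damped steady states. As the damping vanishes, all the injected mass is dissipated at frequencies tending to $0$, and all the injected energy at frequencies tending to $\infty$.

{\rm(ii)} There is an absolute constant $C$ with the following property. Every nonnegative radial function which has finite collision frequency and satisfies \eqref{steady} almost everywhere has a continuous representative on $\R^3\setminus\{0\}$, and
\begin{align*}
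C^{-1}&\le \frac{n(v)}{Q_\Phi^{1/3}\,|v|^{-7/3}}\le C&&\text{for all small }|v|,\\
C^{-1}&\le \frac{n(v)}{P_\Phi^{1/3}\,|v|^{-3}(\log|v|)^{-1/3}}\le C&&\text{for all large }|v|.
\end{align*}
\end{theorem}

The growth condition in \eqref{steady} serves only to exclude a second source of mass located at infinity, see Remark \ref{influx}. We assume no smallness of $\Phi$ and no closeness of $n$ to a power law. The two exponents and the power of the logarithm are conclusions of the theorem.

The closest earlier work is that of C. Collot, H. Dietert and P. Germain \cite{CDG}. They conjectured that the two cascades develop generically, and proved that $|v|^{-7/3}$ is nonlinearly stable as an isotropic steady state. Their forced solutions are perturbations of this power law on the whole frequency range. Thus a flux of mass arrives from infinity, and the source is small compared with that flux. See also the recent preprint \cite{Wa} on the stability of the Kolmogorov--Zakharov spectrum. Problem \eqref{steady} has no explicit solution to perturb, and the amplitude of $\Phi$ is not a small parameter, since it can be scaled out. To our knowledge, neither the existence of a cascade sustained by the source alone nor the logarithmically corrected law had been proved.

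For the coagulation equation, which has a single cascade, M. Ferreira, J. Lukkarinen, A. Nota and J. Vel\'azquez \cite{FLNV1} constructed forced steady states and obtained two-sided bounds for their averages over shells. We borrow from them the idea of reading such bounds off a flux identity.

We do not prove that the cascade is unique, or that the ratios in Theorem \ref{main}(ii) converge. For some coagulation kernels the corresponding ratio does oscillate \cite{FLNV2}. Stability in time and anisotropic sources are also left open.

\subsection{Ideas of the proof}
Write $n(v)=f(\omega)$ with $\omega=|v|^2$. After multiplication by $\sqrt\omega$, the collision operator is a constant times the second derivative of a cubic form $K[f]$ with a nonnegative kernel. This is a reformulation of the monotonicity formula of \cite{Lu,EV}. It turns \eqref{steady} into the statement that $K[f]$ is linear below the source and constant above it.

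Let $M(R)$ be the mass below $R$ and $m(R)$ the mass in $[R,2R]$. For a regular spectrum one expects $K[f](R)\simeq M(R)m(R)^2$. Below the source this gives $M(R)\simeq R^{1/3}$. Above the source it reads $M\,(dM/d\log R)^2\simeq1$, so that $M(R)\simeq(\log R)^{2/3}$ and $m(R)\simeq(\log R)^{-1/3}$.

The difficulty is that $K$ does not control concentrated spectra. It vanishes on a Dirac mass of any size, and the collision operator does not smooth measures carried by a lattice. We deal with this in two ways.

First, we divide the equation by $f$ and integrate over a set $E$. This shows that waves concentrated outside $E$ would make $f$ grow on $E$, however small $f$ is there, which is impossible in a steady state. It gives an upper bound for the mass of each shell. Combined with an estimate for $\log f$ in the spirit of J. Moser \cite{Mo}, it also gives pointwise lower bounds.

Second, the rate at which a given frequency loses mass is an increasing function of $f$. Consequently $K[h]$ is convex when $h$ is the singular part of $f$, and this forces $h=0$. When $h$ is instead the part of $f$ above a high level, the same computation gives a self-improving inequality of Gehring type \cite{Ge}, and then the pointwise upper bound at low frequencies.

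At high frequencies most collisions involve two much lower frequencies. They act on $f$ as the generator of a symmetric jump process, and the upper bound follows from an estimate on its heat kernel.

\subsection{The kinetic model}
For frequencies satisfying $\omega_0+\omega_1=\omega_2+\omega_3$ let
\[
w=\min_{0\le j\le3}\sqrt{(\omega_j)_+},\qquad f_j=f(\omega_j).
\]
Any three of the $\omega_j$ are coordinates on this resonant set, and the changes of coordinates have unit Jacobian. Also $\max(\omega_2,\omega_3)>\omega_0/2$ when $w>0$. We use both facts throughout.

The classical integration over the angles (see \cite{EV,CDG}) gives, for $n(v)=f(|v|^2)$,
\[
\mathcal C[n](v)=\pi^2\omega^{-1/2}\big(G[f]-\Gamma[f]f\big)(\omega),
\]
where
\begin{align*}
G[f](\omega_0)&=\iint w\,f_1f_2f_3\,d\omega_2d\omega_3,\\
\Gamma[f](\omega_0)&=\iint w\,(f_1f_2+f_1f_3-f_2f_3)\,d\omega_2d\omega_3 .
\end{align*}
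Writing $\Phi(v)=\pi^2\omega^{-1/2}\varphi(\omega)$, the steady equation becomes
\begin{equation}\label{eq}
\Gamma[f]\,f=G[f]+\varphi .
\end{equation}
From now on $\varphi\in C_c(0,\infty)$ is nonnegative and not identically zero, and
\[
Q=\int_0^\infty\varphi\,d\omega=\frac{Q_\Phi}{2\pi^3},\qquad P=\int_0^\infty\omega\varphi\,d\omega=\frac{P_\Phi}{2\pi^3}.
\]

\subsubsection{The loss rate}
In each term of $\Gamma$ we take the two arguments of $f$ as variables. This gives $\Gamma[f](\omega)=\iint q(\omega;a,b)f(a)f(b)\,da\,db$, where $q$ is symmetric in $(a,b)$ and, for $a\le b$,
\begin{equation}\label{q}
q(\omega;a,b)=\sqrt{a\wedge\omega}+\sqrt{a\wedge(\omega-b+a)_+}-\sqrt{a\wedge\omega\wedge(a+b-\omega)_+}\,.
\end{equation}
In particular
\begin{equation}\label{qprop}
0\le q\le2\sqrt{a\wedge\omega},\qquad q>0\iff b-a<\omega,\qquad q=2\sqrt a\ \text{ if }a+b\le\omega .
\end{equation}

\subsubsection{Admissible spectra}
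For a nonnegative measure $f$ on $(0,\infty)$ we set
\begin{gather*}
H(\omega)=f\big((\omega,\infty)\big),\qquad M(\omega)=\int_{(0,\omega]}\sqrt x\,df,\qquad m(\omega)=M(2\omega)-M(\omega),\\
N(\omega)=\int\sqrt{x\wedge\omega}\,df=M(\omega)+\sqrt\omega H(\omega),\qquad \widetilde m(\omega)=\frac1{\sqrt\omega}\int (x\wedge\omega)\,df,\\
I(\omega)=\iint\sqrt{a\wedge b\wedge\omega}\,df(a)df(b)=\int_0^\omega H(s)^2\,d\sqrt s .
\end{gather*}
We call $f$ \textit{admissible} if $I(1)<\infty$. The collision frequency is comparable to $\omega^{-1/2}I(\omega)$, so this says that it is finite for $v\ne0$. Since $N(s)H(s)\le I(s)$, all the quantities above are then finite.

For an admissible measure, $\Gamma[f]$ is the continuous function defined by the kernel $q$. We define $G[f]$ as the image of $w\,df_1df_2df_3$ under $\omega_0=\omega_2+\omega_3-\omega_1$. It is locally finite, because its mass on $[R,2R]$ is at most $2H(R/2)I(2R)$.

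\subsection{Organization of the paper}
Section \ref{sec:est} contains the flux and entropy estimates. In Section \ref{sec:exist} we construct cascades. In Section \ref{sec:laws} we state the Kolmogorov--Zakharov laws, prove them on average, and give a criterion for pointwise lower bounds. The pointwise laws are proved in Section \ref{sec:IR} at low frequencies and in Section \ref{sec:UV} at high frequencies.

\subsection{Notations}
We write $a\wedge b=\min(a,b)$ and identify a function with the measure of which it is the density. The notation $A\lesssim B$ stands for $A\le CB$ with an absolute constant $C$, and $A\simeq B$ for $A\lesssim B\lesssim A$. Dependence on parameters is shown by subscripts. A constant $C_f$ may depend on both $f$ and $\varphi$.

\section{Flux and entropy estimates for the collision operator}\label{sec:est}
We first express the collision operator through a flux potential. We then show that steady measures are positive functions, and bound their mass on each dyadic shell.

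\subsection{The flux potential}
Let $k(\omega;a,b,c)$ be symmetric in $(a,b,c)$ and given, for $a\le b\le c$ and $d=a+b-c$, by
\begin{equation}\label{k}
k=\sqrt a\,\big(b-a-|\omega-c|\big)_++\sqrt{d_+}\,\min(\omega-d,\,c-\omega,\,c-b)_+ .
\end{equation}
Define
\[
K[f](\omega)=\frac13\iiint k(\omega;a,b,c)\,df(a)df(b)df(c)\ge0 .
\]

\begin{lemma}\label{flux}
Let $f$ be admissible. Then $K[f]$ is continuous, tends to $0$ as $\omega\to0$, and satisfies
\begin{gather}
K[f](\omega)\le4\sqrt\omega\,N(\omega)\widetilde m(\omega)H(\omega/2)\le8N(\omega)\widetilde m(\omega)^2\le8N(\omega)^3,\label{Kup}\\
K[f]''=G[f]-\Gamma[f]f\quad\text{in }\mathcal D'(0,\infty).\label{Kpp}
\end{gather}
Moreover, suppose that $\psi\ge0$ is continuous, that $\psi''$ is a locally finite measure on $(0,\infty)$, and that $\int\psi\,(G[f]+If)<\infty$. Then
\begin{equation}\label{test}
\int\psi\,\big(G[f]-\Gamma[f]f\big)\le\int K[f]\,d(\psi'')_+ ,
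\end{equation}
with equality if $\psi=1$.
\end{lemma}

\begin{proof}
The first term of \eqref{k} vanishes unless $c-b+a<\omega<c+b-a$. The second vanishes unless $0<d<\omega<c$, and then $d\le a$ and $c-b\le a$. Hence
\begin{equation}\label{kup}
k\le2\sqrt{a\wedge\omega}\;(b\wedge\omega)\,\one_{c>\omega/2}.
\end{equation}
This gives \eqref{Kup}. Dominated convergence gives continuity, and also $N(0+)=0$.

The condition on $\psi$ makes each of the four terms of the collision operator integrable against $\psi$. Relabeling the frequencies in each of them,
\[
\int\psi\,\big(G[f]-\Gamma[f]f\big)=\iiint w\,(\psi_0+\psi_1-\psi_2-\psi_3)\,df_1df_2df_3 .
\]
Let $a\le b\le c$ be the values of $\omega_1,\omega_2,\omega_3$. The sum of the integrand over the three choices $\omega_1=a,b,c$ is
\[
\sqrt a\,\big(\psi(c+b-a)+\psi(c-b+a)-2\psi(c)\big)+\sqrt{d_+}\,\big(\psi(c)+\psi(d)-\psi(a)-\psi(b)\big),
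\]
which equals $\int k(\omega;a,b,c)\,d\psi''(\omega)$. This proves \eqref{test}. Taking $\psi\in C_c^\infty$ gives \eqref{Kpp}.
\end{proof}

\subsection{Absolute continuity and positivity}
In the rest of this section $\gamma\ge0$ is a continuous function on $(0,\infty)$, and $f$ is an admissible measure such that
\begin{equation}\label{eqg}
(\Gamma[f]+\gamma)f=G[f]+\varphi,\qquad \sup K[f]<\infty .
\end{equation}

\begin{lemma}\label{ac}
The measure $f$ is absolutely continuous. On each compact subset of $(0,\infty)$ its density is a.e. bounded below by a positive constant.
\end{lemma}

\begin{proof}
Let $h$ be the singular part of $f$. Any term of $G[f]$ which contains the factor $f-h$ is absolutely continuous. Taking singular parts in \eqref{eqg} therefore gives $\Gamma[f]h\le G[h]$. Since $q\ge0$,
\[
K[h]''=G[h]-\Gamma[h]h\ge(\Gamma[f]-\Gamma[h])\,h\ge\Gamma[f-h]\,h\ge0 .
\]
Thus $K[h]$ is convex. It is bounded by $K[f]$, hence nonincreasing. As it is nonnegative and vanishes at $0$, it is zero, and so $\Gamma[f-h]h=0$. Now $f-h\ne0$ because $(\Gamma[f]+\gamma)(f-h)\ge\varphi$. By \eqref{qprop}, $\Gamma[f-h]>0$ everywhere. Hence $h=0$.

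The function $\Gamma[f]+\gamma$ is locally bounded, so $f$ is locally bounded below on any interval where $\varphi>0$. If $f$ is locally bounded below on $(x_1,x_2)$, then so are $G[f]$ and $f$ on $((2x_1-x_2)_+,2x_2-x_1)$. Iterating, we exhaust $(0,\infty)$.
\end{proof}

\subsection{The entropy inequality}
For a bounded measurable set $E\subset(0,\infty)$ define a symmetric kernel $\kappa_E$ by setting, for $a\le b$,
\begin{equation}\label{kappa}
\begin{split}
\kappa_E(a,b)={}&\int\one_E(x)\one_E(a+b-x)\sqrt{a\wedge x\wedge(a+b-x)}\,dx\\
&+2\int\one_E(x)\one_E(x+b-a)\sqrt{a\wedge x}\,dx .
\end{split}
\end{equation}
The point of the next lemma is that its left side does not involve the values of $f$ on $E$.

\begin{lemma}\label{entropy}
Let $h=f\one_{E^c}$. Then
\[
\iint\kappa_E(a,b)\,h(a)h(b)\,da\,db\le\int_E(\Gamma[f]+\gamma)\,d\omega .
\]
\end{lemma}

\begin{proof}
By \eqref{eqg} and Lemma \ref{ac}, the right side is at least $\int_EG[f]/f$. In $G[f]$ we keep only the configurations where exactly one of $\omega_1,\omega_2,\omega_3$ lies in $E$. Call the other two $a\le b$.

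If $\omega_1\in E$, we obtain the first integral in \eqref{kappa} with the extra factor $f(a+b-x)/f(x)$. The substitution $x\mapsto a+b-x$ inverts this factor and preserves the rest. Since $t+t^{-1}\ge2$, dropping the factor gives a lower bound.

The cases $\omega_2\in E$ and $\omega_3\in E$ are equal. After symmetrizing in $(a,b)$ they contribute together the kernel
\[
\int\one_E(x)\one_E(x+b-a)\sqrt{a\wedge x}\,\Big(\frac{f(x+b-a)}{f(x)}+\frac{f(x)}{f(x+b-a)}\Big)dx,
\]
and the bracket is at least $2$.
\end{proof}

\subsection{The mass of a shell}

\begin{proposition}\label{shell}
Let $R>0$ and $K_*=\sup_{\omega\le3R}K[f](\omega)$. Then
\begin{align}
M(R/2)\,m(R)^2&\lesssim K_*,\label{shell1}\\
m(R)&\lesssim K_*^{1/3}+\Big(R^{-1/2}\int_{R/8}^{R/4}\gamma\,d\omega\Big)^{1/2}.\label{shell2}
\end{align}
\end{proposition}

\begin{proof}
The function $f(\lambda\,\cdot)$ solves \eqref{eqg} with $\lambda^{-5/2}\gamma(\lambda\,\cdot)$ and $\lambda^{-5/2}\varphi(\lambda\,\cdot)$. This dilation multiplies masses by $\lambda^{-3/2}$ and $K$ by $\lambda^{-9/2}$. We may therefore assume $R=8$. Let
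\[
U=\int_8^{16}f\simeq m(8),\qquad X=\iint_{a\ge4,\ \frac14<b-a<2}f(a)f(b)\,da\,db .
\]

\noindent\underline{Flux bounds.} We claim that
\begin{equation}\label{UX}
M(6)\,U^2+XU\lesssim K_* .
\end{equation}
For $x\le y\le z$, the two terms of \eqref{k} give respectively
\begin{align}
\int_0^{20}k(\omega;x,y,z)\,d\omega&\gtrsim\sqrt x&&\text{if }y-x\ge\tfrac18,\ \ z-y+x\le18,\label{low1}\\
\int_0^{20}k(\omega;x,y,z)\,d\omega&\gtrsim1&&\text{if }x\ge4,\ \ \tfrac18\le z-y\le2,\ \ z\le20.\label{low2}
\end{align}
Triples with $x\le6$ and $y,z\in[8,16]$ satisfy the conditions of \eqref{low1}. This bounds $M(6)U^2$ and proves \eqref{shell1}.

Next take $(a,b)$ as in $X$ and $c\in[8,16]$, and order these numbers as $x\le y\le z$. Either $z=c$, or $z=b$ and $z-y\le2$. In both cases $z-y+x\le18$. If $y-x\ge\frac18$ we use \eqref{low1}. Otherwise $z=b$, $\frac18\le z-y\le2$ and $z\le20$, and we use \eqref{low2}. This proves \eqref{UX}.

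\smallskip
\noindent\underline{Entropy bound.} Take $E=[1,2]$ and put
\[
D(a,b)=\int_Eq(\omega;a,b)\,d\omega-\kappa_E(a,b)\one_{a,b\notin E}.
\]
Lemma \ref{entropy} says that $\iint D\,f(a)f(b)+\int_E\gamma\ge0$. For $a\le b$ we distinguish four cases.
\begin{itemize}
\item If $b-a\ge2$, then $D\le0$ by \eqref{qprop}.
\item If $a\ge4$ and $b-a\le\frac14$, then $q\le\sqrt\omega$ on $E$, so
\[
D\le\int_1^2\sqrt x\,dx-2\int_1^{7/4}\sqrt x\,dx<-\tfrac12 .
\]
\item If $a\ge4$ and $\frac14<b-a<2$, then $D\lesssim1$.
\item If $a<4$ and $b-a<2$, then $b<6$ and $D\lesssim\sqrt{ab}$. For $b\ge\frac12$ this follows from \eqref{qprop}. For $b<\frac12$ we have $q=2\sqrt a$ on $E$ and $\kappa_E\ge2\sqrt a\,(1-b)$.
\end{itemize}
Cut $[8,16]$ into intervals of length $\frac14$. By the Cauchy--Schwarz inequality, $U^2$ is at most a constant times the integral of $f(a)f(b)$ over the second region. Therefore
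\[
U^2\lesssim M(6)^2+X+\int_E\gamma\lesssim\frac{K_*^2}{U^4}+\frac{K_*}{U}+\int_E\gamma,
\]
and \eqref{shell2} follows.
\end{proof}

\section{Existence of dual cascades}\label{sec:exist}
In this section we add a damping at both ends of the spectrum, solve the damped equation by a fixed point argument, and remove the damping with the help of Proposition \ref{shell}.

\subsection{Definition of a solution}

\begin{definition}\label{defcascade}
A \textit{cascade} driven by $\varphi$ is an admissible function $f$ which satisfies \eqref{eq} almost everywhere, with $M(R)=o(R^{1/3})$ as $R\to\infty$.
\end{definition}

For a cascade, a dyadic summation gives $N(R)=o(R^{1/3})$. By Lemma \ref{flux} we then have $K[f]''=-\varphi$, $K[f](0+)=0$ and $K[f](R)=o(R)$. Hence
\begin{equation}\label{fluxid}
K[f](\omega)=\int_0^\infty(\omega\wedge x)\,\varphi(x)\,dx\le\min(Q\omega,P).
\end{equation}
In particular \eqref{eqg} holds with $\gamma=0$.

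\begin{remark}\label{influx}
By \eqref{Kpp}, $K'$ is the flux of mass towards $0$ and $K-\omega K'$ is the flux of energy towards $\infty$. Identity \eqref{fluxid} says that these fluxes are $(Q,0)$ below the source and $(0,P)$ above it. Without the growth condition, \eqref{fluxid} would hold with an additional term $A\omega$, $A\ge0$, which is a flux of mass entering from infinity.
\end{remark}

For $0<\nu\le1$ let $\gamma_\nu(\omega)=\nu(\omega^{-5/6}+\omega^{3/2})$. This amounts to adding $-\pi^2\nu(|v|^{-8/3}+|v|^2)\,n$ to the right side of \eqref{KWE}. A \textit{damped state} is a function $f_\nu\ge0$ with
\begin{equation}\label{damped}
\int\gamma_\nu f_\nu\,d\omega<\infty,\qquad(\Gamma[f_\nu]+\gamma_\nu)f_\nu=G[f_\nu]+\varphi .
\end{equation}

\subsection{Main result}

\begin{theorem}\label{thmexist}
For each $\nu\in(0,1]$ there is a damped state. Every sequence of damped states with $\nu\to0$ has a subsequence which converges vaguely on $(0,\infty)$ to a cascade. Moreover, for every $\varepsilon>0$,
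\begin{equation}\label{anom}
\lim_{\nu\to0}\int_0^\varepsilon\gamma_\nu f_\nu\,d\omega=Q,\qquad\lim_{\nu\to0}\int_{1/\varepsilon}^\infty\omega\gamma_\nu f_\nu\,d\omega=P .
\end{equation}
\end{theorem}

\subsection{The damped equation}
Let $B=2Q/\nu$ and $0<\eta\le1$. Let $\mathcal B$ be the set of nonnegative measures on $(0,\infty)$ with $\int(\sqrt\omega+\eta\gamma_\nu)\,df\le B$. Since $\gamma_\nu\to\infty$ at both ends, $\mathcal B$ is convex and compact for the weak convergence of finite measures. Define
\[
\mathcal Tf=\frac{\big(\sqrt\omega-\eta\Gamma[f]\big)f+\eta\,G[f]+\eta\varphi}{\sqrt\omega+\eta\gamma_\nu}.
\]

\noindent\underline{Positivity.} For $f\in\mathcal B$, H\"older's inequality gives
\[
\int df\le\Big(\int\sqrt\omega\,df\Big)^{5/8}\Big(\int\omega^{-5/6}df\Big)^{3/8}\le B(\eta\nu)^{-3/8}.
\]
By \eqref{qprop}, $\eta\Gamma[f]\le2B^2\nu^{-3/4}\eta^{1/4}\sqrt\omega$. We fix $\eta$ so small that this is at most $\sqrt\omega$. Then $\mathcal Tf\ge0$.

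\smallskip
\noindent\underline{Stability.} By Lemma \ref{flux} with $\psi=1$, and since $\gamma_\nu\ge\nu\sqrt\omega$,
\[
\int(\sqrt\omega+\eta\gamma_\nu)\,d\mathcal Tf=\int\sqrt\omega\,df+\eta Q\le\frac{B}{1+\eta\nu}+\eta Q\le B .
\]

\noindent\underline{Continuity.} For $\psi\in C_c(0,\infty)$, the number $\int\psi\,d\mathcal Tf$ is a constant plus integrals of bounded continuous functions against $f$ and $f\otimes f\otimes f$. As $\mathcal B$ is tight, $\mathcal T:\mathcal B\to\mathcal B$ is continuous.

\smallskip
The Schauder--Tychonoff theorem gives a fixed point, which is a measure solving \eqref{damped}. Its total mass $M(\infty)$ is finite, so $K$ is bounded by \eqref{Kup}. By Lemma \ref{ac} it is a function.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thmexist}]
Let $f_\nu$ be any damped state. Since $M(\infty)<\infty$, we have $\widetilde m(\omega)\to0$ as $\omega\to\infty$. By Lemma \ref{flux}, $K[f_\nu]$ vanishes at both ends and $K[f_\nu]''=\gamma_\nu f_\nu-\varphi$. Hence
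\begin{equation}\label{Knu}
K[f_\nu](\omega)=\int_0^\infty(\omega\wedge x)\,(\varphi-\gamma_\nu f_\nu)\,dx\le\min(Q\omega,P).
\end{equation}
Integrating \eqref{damped}, and letting $\omega\to\infty$ in \eqref{Knu}, we find
\begin{equation}\label{balance}
\int\gamma_\nu f_\nu=Q,\qquad\int\omega\gamma_\nu f_\nu=P .
\end{equation}
Combining \eqref{shell2}, \eqref{Knu} and \eqref{balance}, the shell masses of $f_\nu$ satisfy
\begin{align*}
m(R)&\lesssim_\varphi R^{1/3}+\min\big(\nu^{1/2}R^{-1/6},\,\nu^{-1}R^{4/3}\big)&&(R\le1),\\
m(R)&\lesssim_\varphi 1+\min\big(\nu^{1/2}R,\,\nu^{-1}R^{-2}\big)&&(R\ge1).
\end{align*}
Since $\min(x,y)\le x^{2/3}y^{1/3}$, we obtain, uniformly in $\nu$,
\begin{equation}\label{unif}
m(R)\lesssim_\varphi(R\wedge1)^{1/3}.
\end{equation}

Thus $\gamma_\nu f_\nu\to0$ in $L^1_{loc}(0,\infty)$. We now use R. Fj{\o}rtoft's argument \cite{Fj}. By \eqref{balance}, for every $\delta>0$,
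\[
\int_{1/\delta}^\infty\gamma_\nu f_\nu\le\delta P,\qquad\int_0^\delta\omega\gamma_\nu f_\nu\le\delta Q .
\]
This proves \eqref{anom}. It also shows that $\int(\omega\wedge x)\gamma_\nu f_\nu\,dx\to0$ for each $\omega$.

By \eqref{unif}, the measures $(1\wedge\sqrt\omega)f_\nu$ are bounded and tight. Along a subsequence they converge weakly to $(1\wedge\sqrt\omega)f$, where $f$ is a measure satisfying \eqref{unif}. In particular $f$ is admissible and $M(R)=O(\log R)$. The kernel $k$ is continuous and obeys \eqref{kup}, so $K[f_\nu]\to K[f]$ pointwise. Passing to the limit in \eqref{Knu} gives \eqref{fluxid}. By \eqref{Kpp} the measure $f$ solves \eqref{eq}, and by Lemma \ref{ac} it is a function.
\end{proof}

\section{The Kolmogorov--Zakharov laws}\label{sec:laws}
The remaining sections are devoted to the following result.

\begin{theorem}\label{thmlaws}
Every cascade agrees a.e. with a positive continuous function $f$ which solves \eqref{eq} at every point. Moreover, with absolute implicit constants,
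\begin{align*}
f(\omega)&\simeq Q^{1/3}\omega^{-7/6}&&\text{for all small }\omega,\\
f(\omega)&\simeq P^{1/3}\omega^{-3/2}(\log\omega)^{-1/3}&&\text{for all large }\omega .
\end{align*}
\end{theorem}

The function $Af(\lambda\,\cdot)$ is a cascade with rates $A^3\lambda^{-7/2}Q$ and $A^3\lambda^{-9/2}P$. We may therefore assume from now on that
\[
Q=1,\qquad\min\operatorname{supp}\varphi=1 .
\]
By \eqref{fluxid}, $K[f](\omega)=\omega$ for $\omega\le1$ and $K[f](\omega)=P$ for large $\omega$.

We call a scale $R$ \textit{inertial} if $R\le1$ or $R\ge R_0$. The threshold $R_0\ge2$ may depend on $f$, on $\varphi$ and on the auxiliary parameters in use, and we increase it whenever needed. For inertial $R$ we put
\[
F(R)=\begin{cases}R^{-7/6},&R\le1,\\ P^{1/3}R^{-3/2}(\log R)^{-1/3},&R\ge R_0,\end{cases}\qquad\tau(R)=M(R)\,R\,F(R).
\]

\subsection{The laws on average}

\begin{proposition}\label{average}
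For all $\omega>0$,
\begin{equation}\label{global}
N(\omega)\lesssim\omega^{1/3},\qquad H(\omega)\lesssim\min(\omega^{-1/6},P^{1/3}\omega^{-1/2}),\qquad I(\omega)\lesssim\omega^{1/6},
\end{equation}
and $I$ is bounded. Moreover
\begin{gather}
M(R)\simeq N(R)\simeq\begin{cases}R^{1/3},&R\le1,\\ P^{1/3}(\log R)^{2/3},&R\ge R_0,\end{cases}\label{mass}\\
H(R)\lesssim RF(R),\qquad\int_0^R\omega f\,d\omega\lesssim R^2F(R)\qquad\text{for inertial }R.\label{tails}
\end{gather}
Finally, there is an absolute constant $L_0\ge1$ such that
\begin{equation}\label{window}
\int_{R/L_0}^{L_0R}f\,d\omega\gtrsim RF(R)\qquad\text{for }R\ge R_0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{shell2} and \eqref{fluxid}, $m(R)\lesssim\min(R,P)^{1/3}$. Dyadic summation gives \eqref{global}, the boundedness of $I$, and \eqref{tails} for $R\le1$. For $R\le1$ and $L\ge1$, \eqref{Kup} gives
\[
\tfrac12(R/L)^{1/3}\le N(R/L)\le M(R)+\sqrt{R/L}\,H(R)\le M(R)+CL^{-1/2}R^{1/3}.
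\]
Taking $L$ large proves \eqref{mass} for $R\le1$.

For large $\omega$, \eqref{Kup} gives $\widetilde m(\omega)\gtrsim(P/N(\omega))^{1/2}$. On the other hand
\[
\sum_{2^j\le R}2^{-j/2}(x\wedge2^j)\lesssim\sqrt{x\wedge R}.
\]
Therefore, for $R\ge R_0$,
\[
N(R)\gtrsim\sum_{2^j\le R}\widetilde m(2^j)\gtrsim\big(P/N(R)\big)^{1/2}\log R .
\]
Since $N-M\lesssim P^{1/3}$, this is the lower bound in \eqref{mass}. Now \eqref{shell1} gives $m(R)\lesssim P^{1/3}(\log R)^{-1/3}$ for $R\ge R_0$. Summing, and increasing $R_0$, we get the upper bound in \eqref{mass} and \eqref{tails}.

It follows that $\widetilde m(R)\gtrsim R^{3/2}F(R)$ for $R\ge R_0$. By \eqref{tails}, the frequencies outside $[R/L,LR]$ contribute at most $CL^{-1/2}R^{3/2}F(R)$ to $\widetilde m(R)$. Taking $L$ large proves \eqref{window}.
\end{proof}

\subsection{Collisions with two low frequencies}
Fix an inertial scale $R$ and $0<\varepsilon\le\frac1{16}$. Let $\beta$ be the image of the measure $2\sqrt{a\wedge b}\,f(a)f(b)\,da\,db$ on $(0,\varepsilon R]^2$ under $(a,b)\mapsto a-b$. It is a finite even measure on $[-\varepsilon R,\varepsilon R]$, and we write $|\beta|$ for its total mass. Put
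\[
\mathcal Au(\omega)=\int\big(u(\omega+y)-u(\omega)\big)\,d\beta(y).
\]
Let $G^\sharp$ be the part of $G[f]$ where at least two of $\omega_1,\omega_2,\omega_3$ exceed $\varepsilon R$. Let $\Gamma^\sharp$ be the part of $\iint q\,f(a)f(b)$ where $\max(a,b)>\varepsilon R$.

\begin{lemma}\label{split}
Write $\tau=\tau(R)$. Then $\int|y|\,d\beta\lesssim\tau R$. For a.e. $\omega\in(2\varepsilon R,R/\varepsilon)$ we have
\begin{equation}\label{spliteq}
\mathcal Af+G^\sharp-\Gamma^\sharp f+\varphi=0,
\end{equation}
and
\begin{equation}\label{splitb}
0\le\Gamma^\sharp(\omega)\lesssim_\varepsilon\tau,\qquad0\le G^\sharp(\omega)\lesssim_\varepsilon\tau\,\|f\|_{L^\infty(\omega/2,\infty)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega>2\varepsilon R$. If two of $\omega_1,\omega_2,\omega_3$ are at most $\varepsilon R$, they are $\omega_1$ and one of $\omega_2,\omega_3$, and the third exceeds $\varepsilon R$. These configurations contribute $\beta*f$ to $G[f]$. By \eqref{qprop}, the pairs $a,b\le\varepsilon R$ contribute $|\beta|$ to $\Gamma[f]$. This proves \eqref{spliteq}.

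Next, $\int|y|\,d\beta\lesssim M(R)\int_0^R\omega f$ and $\Gamma^\sharp\lesssim N(\omega)H(\varepsilon R)$. In $G^\sharp$ we bound the factor of largest frequency by its supremum and integrate over the other two frequencies, which again gives $N(\omega)H(\varepsilon R)$. We conclude by Proposition \ref{average}.
\end{proof}

\subsection{A criterion for pointwise lower bounds}
The next proposition applies at both ends of the spectrum.

\begin{proposition}\label{lower}
Let $L\ge8$ and let $R$ be inertial. Suppose that $f\ge F(R)/L$ on a set $A\subset[R/L,LR]$ with $|A|\ge R/L$. Then $f\gtrsim_LF(R)$ a.e. on $[R,2R]$.
\end{proposition}

\begin{proof}
All constants in this proof may depend on $L$. We use Lemma \ref{split} with $\varepsilon=1/(16L)$. We write $F=F(R)$ and dilate the frequencies so that $R=1$. Then $\tau=M(1)F\simeq M(\varepsilon)F$. Let $u=\log(f/F)$.

\smallskip
\noindent\underline{Step 1: increments of $u$ along many shifts.}
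Let $\zeta$ be a smooth cutoff equal to $1$ on $[\frac1{2L},3L]$ and supported in $[\frac1{4L},4L]$. Since $\beta$ is even, the inequality between arithmetic and geometric means gives
\[
\int\zeta^2\,\frac{\mathcal Af}{f}\,dx\ge-\frac12\iint\big(\zeta(x+y)-\zeta(x)\big)^2\,dx\,d\beta(y)\ge-C\tau .
\]
Multiplying \eqref{spliteq} by $\zeta^2/f$, we deduce that $\int\zeta^2G^\sharp/f\lesssim\tau$.

In $G^\sharp$ keep the configurations $\{\omega_1,\omega_2\}=\{a,b\}$ with $a\le\varepsilon$ and $b\in A$. With $J=[\frac1{2L},2L]$ and $y=b-a$, we obtain
\[
\int_0^\varepsilon\sqrt a\,f(a)\int_Af(b)\int_J\Big(\frac{f(x+y)}{f(x)}+\frac{f(x)}{f(x+y)}\Big)dx\,db\,da\lesssim M(\varepsilon)F .
\]
Choose a value of $a$ for which the inner double integral is $O(F)$, and apply Chebyshev's inequality in $b$. Since $|\log t|\le t+t^{-1}$, we find a set $B\subset(0,L]$ with $|B|\ge\frac1{2L}$ such that
\begin{equation}\label{incr}
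\int_J|u(x+y)-u(x)|\,dx\lesssim1\qquad\text{for all }y\in B .
\end{equation}

\noindent\underline{Step 2: increments along all small shifts.}
Suppose that $z=y-y'$ with $y,y'\in B$ and $|z|\le\frac1{4L}$. Comparing both $u(x)$ and $u(x+z)$ with $u(x+y)$, we get from \eqref{incr}
\begin{equation}\label{incr2}
\int_{3/(4L)}^{2L-1}|u(x+z)-u(x)|\,dx\lesssim1 .
\end{equation}
Now let $|z|\le\frac1{4L}$ be arbitrary, and let $\ell=\lceil4L^2\rceil$. The sets $B+jz/\ell!$, $0\le j\le\ell$, lie in an interval of length $2L$, and the sum of their measures exceeds $2L$. Two of them meet, so $jz/\ell!\in B-B$ for some $1\le j\le\ell$. We apply \eqref{incr2} to this shift $\ell!/j$ times. With $J_0=[1/L,L]$, this gives
\[
\int_{J_0}|u(x+z)-u(x)|\,dx\lesssim1\qquad\text{for all }|z|\le\tfrac1{4L}.
\]
Cutting longer shifts into $\ell$ equal steps, we obtain $\iint_{J_0\times J_0}|u(x)-u(x')|\,dx\,dx'\lesssim1$. Since $u\ge-\log L$ on $A$, the negative part of $u$ satisfies $\int_{J_0}u_-\lesssim1$.

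\smallskip
\noindent\underline{Step 3: a barrier.}
For $x\in[\frac12,3]$, Jensen's inequality now gives
\[
G^\sharp(x)\ge\int_0^\varepsilon\sqrt a\,f(a)\int_1^2f(b)f(x+b-a)\,db\,da\gtrsim M(\varepsilon)F^2\simeq\tau F .
\]
By \eqref{spliteq} and \eqref{splitb} there is a constant $\Lambda$ with $(\Lambda\tau-\mathcal A)f\gtrsim\tau F$ a.e. on $[\frac12,3]$. Let $\chi$ be a smooth cutoff equal to $1$ on $[1,2]$ and supported in $(\frac12,3)$. We have $|\mathcal A\chi|\lesssim\tau$. So for a small constant $c>0$ the function $g=f-cF\chi$ satisfies
\[
(\Lambda\tau+|\beta|)\,g\ge\beta*g\ \text{ a.e. on }[\tfrac12,3],\qquad g\ge0\ \text{ elsewhere}.
\]
Hence $\|g_-\|_\infty\le\frac{|\beta|}{\Lambda\tau+|\beta|}\|g_-\|_\infty$. As $g_-$ is bounded, it vanishes.
\end{proof}

\section{The inverse cascade}\label{sec:IR}
At low frequencies we prove the lower bound first. It provides the coercivity needed for the upper bound.

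\subsection{The lower bound}

\begin{proposition}\label{IRlow}
We have $f\gtrsim\omega^{-7/6}$ a.e. on $(0,1]$.
\end{proposition}

\begin{proof}
Let $R\le1$ and $\kappa=\kappa_{(0,R]}$. We first show that, for $a\le b$,
\begin{equation}\label{super}
\kappa(a,b)-\int_0^Rq(\omega;a,b)\,d\omega\ge\tfrac23\sqrt a\,b\,\one_{b\le R}.
\end{equation}
Put
\[
\rho(t)=\int_0^{t_+}\sqrt{a\wedge x}\,dx,\qquad\sigma(t)=\int_0^{t_+}\sqrt{a\wedge x\wedge(a+b-x)_+}\,dx .
\]
By \eqref{q} and \eqref{kappa}, the left side of \eqref{super} equals
\[
\sigma(R)-\rho(R)+\rho(R-b+a)+\big(\sigma(R)-\sigma(a+b-R)\big)_+ .
\]
If $R<b$ this is nonnegative, because $\sigma(R)=\rho(R)$. If $R\ge b$, then
\[
\rho(R)-\rho(R-b+a)=\sqrt a\,(b-a)=\sigma(b)-\sigma(a)\le\sigma(R)-\sigma(a+b-R),
\]
so the expression is at least $\sigma(b)=\sqrt a\,(b-a/3)$. This proves \eqref{super}.

We integrate \eqref{super} against $f(a)f(b)$. Since $\sqrt a\,b\ge(ab)^{3/4}$, and $M(\omega)\simeq\omega^{1/3}$ for $\omega\le R$,
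\begin{equation}\label{super2}
\iint\kappa\,f(a)f(b)\,da\,db-\int_0^R\Gamma[f]\,d\omega\ge\frac23\Big(\int_0^Ra^{3/4}f\,da\Big)^2\gtrsim R^{7/6}.
\end{equation}

For $\delta>0$ let $Z=\{\omega\le R:f>\delta\omega^{-7/6}\}$, $E=(0,R]\setminus Z$ and $h=f\one_{E^c}$. From \eqref{kappa},
\[
\kappa\le3R\sqrt{a\wedge b\wedge R},\qquad\kappa-\kappa_E\le6|Z|\sqrt{a\wedge b\wedge R}.
\]
Also $f-h\le\delta\omega^{-7/6}$, so \eqref{global} gives
\[
\iint\sqrt{a\wedge b\wedge R}\;f(a)(f-h)(b)\,da\,db\lesssim\delta\int_0^RH(s)s^{-1/6}\,d\sqrt s\lesssim\delta R^{1/6}.
\]
Consequently
\[
\iint\kappa\,f(a)f(b)\le\iint\kappa_E\,h(a)h(b)+C(|Z|+\delta R)R^{1/6}.
\]
By Lemma \ref{entropy}, the left side of \eqref{super2} is therefore at most $C(|Z|+\delta R)R^{1/6}$. For a small absolute $\delta$ we conclude that $|Z|\gtrsim R$. Now apply Proposition \ref{lower} with $A=Z\setminus(0,|Z|/2)$ and an absolute $L$.
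\end{proof}

\subsection{Higher integrability}
Write $\bo=\omega\wedge1$ and $Y=\bo^{\,7/6}f$. For $R\le1$ and $0<\theta\le\frac1{12}$ let
\[
\psi(\omega)=\min\Big(\frac{\bo}{R},\frac{R}{\bo}\Big)^\theta,\qquad d\mu=\psi\,\frac{d\omega}{\bo},\qquad T(\lambda)=\int(Y-\lambda)_+\,d\mu .
\]
By \eqref{global}, $T(0)=\int\psi\,\bo^{\,1/6}f\lesssim_\theta1$. We shall use that
\begin{equation}\label{slow}
\psi(\omega)\lesssim\psi(c)\,(\overline c/\bo)^\theta\qquad\text{if }\omega\le2c .
\end{equation}

\begin{lemma}\label{gehring}
There are absolute constants $\theta$ and $C$ such that, for all $R\le1$ and $\lambda\ge1$,
\begin{equation}\label{Ge}
T(\lambda)\le C\lambda\,\mu\{Y>\lambda\}+C_f\,\lambda\,\mu\big(\{Y>\lambda\}\cap[1,\infty)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g=\min(f,\lambda\bo^{\,-7/6})$ and $h=f-g$, so that $T(\lambda)=\int\psi\,\bo^{\,1/6}h$. We apply Proposition \ref{IRlow} and \eqref{qprop} to the pairs $a,b\in[\bo/4,\bo/2]$. This gives
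\begin{equation}\label{coer}
\Gamma[f]-\Gamma[h]\ge\Gamma[g]\gtrsim\bo^{\,1/6}.
\end{equation}
On $\{h>0\}$ we have $\Gamma[f]h\le G[f]+\varphi$. Therefore
\begin{equation}\label{T12}
T(\lambda)\lesssim\int\psi\,\big(G[h]-\Gamma[h]h\big)+\int_{\{Y>\lambda\}}\psi\,\big(G[f]-G[h]+\varphi\big).
\end{equation}
All these integrals converge, since $G[h]\le G[f]\le2If$ and $I\le C_f\,\bo^{\,1/6}$.

\smallskip
\noindent\underline{The first integral.} We have $(\psi'')_+\le2\theta\psi\,\omega^{-2}\one_{(0,1)}+\theta\psi(1)\delta_1$. By \eqref{Kup} and \eqref{global}, $K[h](\omega)\lesssim\omega^{7/6}\int_{\omega/2}^\infty h$. By \eqref{test} and \eqref{slow}, the first integral is at most
\[
C\theta\int h(c)\Big(\int_0^{2c\wedge1}\psi\,\omega^{-5/6}\,d\omega+\psi(1)\one_{c>1/2}\Big)dc\lesssim\theta\,T(\lambda).
\]

\noindent\underline{The second integral.} Expand $G[f]-G[h]$ into seven terms, each with at least one factor $g$. Fix $0<\varepsilon\le\frac12$ and split each term into two parts.

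In the first part, some factor $g$ has frequency at least $\varepsilon\bo$. We bound that factor pointwise and integrate over the other two frequencies. This part is $\lesssim\lambda(\varepsilon\bo)^{-7/6}I(\omega)$.

In the second part, all factors $g$ have frequency less than $\varepsilon\bo$. The largest frequency $c>\omega/2$ then carries a factor $h$. The smallest frequency $a$ satisfies $a<\varepsilon\bo\le2\varepsilon\overline c$. By \eqref{slow} and \eqref{global}, the integral of this part against $\psi$ is at most
\[
C\int h(c)\psi(c)\int_0^{2\varepsilon\overline c}\Big(\frac{\overline c}{a}\Big)^\theta H(a)\sqrt a\,f(a)\,da\,dc\lesssim\varepsilon^{1/12}\,T(\lambda).
\]

We choose $\theta$ and $\varepsilon$ to be small absolute constants, and absorb the two multiples of $T(\lambda)$ into the left side of \eqref{T12}. What remains is
\[
T(\lambda)\lesssim\int_{\{Y>\lambda\}}\psi\,\big(\lambda\,\bo^{\,-7/6}I+\varphi\big)\,d\omega .
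\]
On $(0,1)$ we have $I\lesssim\omega^{1/6}$ and $\varphi=0$. On $[1,\infty)$ both $I$ and $\varphi$ are bounded. This proves \eqref{Ge}.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{IRup}
We have $f\le C_f\,\bo^{\,-7/6}$ a.e. The function $f$ has a positive continuous representative which solves \eqref{eq} everywhere, and $\limsup_{\omega\to0}\omega^{7/6}f(\omega)\lesssim1$.
\end{proposition}

\begin{proof}
\underline{Step 1: a bound depending on $f$.}
Since $T'(\lambda)=-\mu\{Y>\lambda\}$ a.e., \eqref{Ge} gives $T\le-C_f\lambda T'$ for $\lambda\ge1$. Hence $T(\lambda)\lesssim\lambda^{-2\delta}$ there, for some $\delta=\delta_f\in(0,1)$. Therefore
\begin{equation}\label{layer}
\int Y^{1+\delta}d\mu=\delta(1+\delta)\int_0^\infty\lambda^{\delta-1}T(\lambda)\,d\lambda
\end{equation}
is bounded uniformly in $R\le1$. Recall that $\psi\simeq1$ on $[R,2R]$, and that $\psi=1$ on $[1,\infty)$ when $R=1$. Summing over dyadic intervals, we find for $1\le p\le1+\delta$
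\begin{equation}\label{Lp}
\|f\|_{L^p(R,\infty)}\le C_f\,R^{1/p-7/6}\qquad\text{for all }R\le1 .
\end{equation}

Let $f^s=f\one_{(s,\infty)}$ and $\check f^s(x)=f^s(-x)$. Since $w=\int_0^\infty\prod_j\one_{\omega_j>s}\,d\sqrt s$, we have
\begin{equation}\label{conv}
G[f](\omega)=\int_0^\omega(f^s*f^s*\check f^s)(\omega)\,d\sqrt s .
\end{equation}
Fix an integer $\ell\ge12$ and define $p_0$ by $1/p_0=1-1/(2\ell)$. For $\omega>R$, one of the first two factors in \eqref{conv} has frequency above $R/2$. So if $1/r=1/p-1/\ell\ge0$, Young's inequality gives
\begin{equation}\label{young}
\|G[f]\|_{L^r(R,R')}\le2\|f\|_{L^p(R/2,\infty)}\int_0^{R'}\|f^s\|_{L^{p_0}}^2\,d\sqrt s .
\end{equation}

Take $\ell$ large in terms of $\delta$. For $R\le1$ and $R'=2R$, the last integral is $O(R^{1/6-1/\ell})$ by \eqref{Lp}. It is also finite for $R'=\infty$, because interpolation between \eqref{global} and \eqref{Lp} gives $\|f^s\|_{L^{p_0}}\le C_fs^{-3/8}$ for $s\ge1$. By \eqref{eq} and \eqref{coer},
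\begin{equation}\label{fG}
f\lesssim\bo^{\,-1/6}(G[f]+\varphi).
\end{equation}
Thus \eqref{Lp} for $p$ implies \eqref{Lp} for $r$. Starting from $p=1$, we reach $p=\infty$ in $\ell$ steps.

\smallskip
\noindent\underline{Step 2: continuity.}
Now $f^s\in L^1\cap L^\infty$. The integrand in \eqref{conv} is therefore continuous in $\omega$, and it is at most $2\|f\|_{L^\infty(\omega/2,\infty)}H(s)^2$. So $G[f]$ is continuous. Since $\Gamma[f]$ is continuous and positive, $(G[f]+\varphi)/\Gamma[f]$ is the required representative. It is positive by Lemma \ref{ac}.

\smallskip
\noindent\underline{Step 3: the absolute constant.}
The last term of \eqref{Ge} is at most $C_f\int_1^\infty Y\,d\mu\le C_fR^\theta$. Hence $T\le-C\lambda T'+C_fR^\theta$, and
\[
T(\lambda)\le C\lambda^{-2\delta}+C_fR^\theta\qquad(\lambda\ge1),
\]
where $C$ and $\delta$ are now absolute. By Step 1, $T$ vanishes beyond the finite level $\sup Y$. So the upper limit of \eqref{layer} as $R\to0$ is bounded by an absolute constant. Put
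\[
[f]_p=\limsup_{R\to0}R^{7/6-1/p}\|f\|_{L^p(R,\infty)} .
\]
Frequencies above any fixed positive threshold do not contribute to this quantity. Hence $[f]_p\lesssim1$ for $1\le p\le1+\delta$. With an absolute $\ell$, \eqref{young} and \eqref{fG} give $[f]_r\lesssim[f]_p[f]_{p_0}^2$. After $\ell$ steps we obtain $[f]_\infty\lesssim1$.
\end{proof}

\section{The direct cascade}\label{sec:UV}
At high frequencies the order is reversed. The upper bound comes from the smoothing effect of $\mathcal A$, and the lower bound then follows from Proposition \ref{lower}. By \eqref{mass},
\begin{equation}\label{tau}
\tau(R)\simeq P^{2/3}R^{-1/2}(\log R)^{1/3}\qquad\text{for }R\ge R_0 .
\end{equation}

\subsection{The heat kernel}
Take $\varepsilon=\frac1{16}$ in Lemma \ref{split}. The semigroup $e^{t\mathcal A}$ on $\R$ is convolution with the probability measure
\[
p_t=e^{-t|\beta|}\sum_{j\ge0}\frac{t^j}{j!}\beta^{*j}.
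\]
Its Fourier transform is $e^{-t\Psi(\xi)}$, where $\Psi(\xi)=\int(1-\cos\xi y)\,d\beta(y)$.

\begin{lemma}\label{heat}
Let $0<\delta<1$, $R\ge R_0$ and $t=\delta/\tau(R)$. Then for all $u\in L^1(\R)\cap L^\infty(\R)$,
\[
\|p_t*u\|_{L^\infty}\le C_\delta R^{-1}\|u\|_{L^1}+\delta\|u\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Let $|\xi|\ge16/R$ and $r=1/(L_0|\xi|)$. The pairs $a\le r/(2L_0)$, $b\in[r/L_0,L_0r]$ enter the definition of $\beta$, and they satisfy $\frac1{2}L_0^{-2}\le|\xi(b-a)|\le1$. By \eqref{mass}, \eqref{window} and \eqref{tau}, there is $\xi_f>0$, independent of $R$, such that
\[
\Psi(\xi)\gtrsim\tau(r)\gtrsim\tau(R)\,(R|\xi|)^{1/4}\qquad\text{for }16/R\le|\xi|\le\xi_f .
\]
Since $f$ is bounded below on $[1,4]$, we also have $\beta\ge\beta_0:=c_f\one_{[-1,1]}$ for some $c_f>0$. In particular $\Psi(\xi)\ge c_f'>0$ for $|\xi|\ge\xi_f$. Finally $t\ge R^{1/3}$ for $R\ge R_0$. These facts give
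\begin{equation}\label{fourier}
\int e^{-t\Psi(\xi)/2}\min(1,\xi^{-2})\,d\xi\lesssim_\delta R^{-1}+e^{-c_f't/2}\lesssim R^{-1}.
\end{equation}

Factor $p_{t/2}$ as the convolution of the measures associated with $\beta-\beta_0$ and with $\beta_0$, and expand the second one in its series. The terms $j=0,1$ give a part $p'$ of $p_{t/2}$ with mass $(1+c_ft)e^{-c_ft}\le\delta$. The remainder $p''$ has Fourier transform bounded by $(\sin\xi/\xi)^2$. By \eqref{fourier}, $p_{t/2}*p''$ has a density bounded by $C_\delta R^{-1}$. Since $p_t=p_{t/2}*p'+p_{t/2}*p''$, the lemma follows.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{UVup}
We have $f(\omega)\lesssim F(\omega)$ for all large $\omega$.
\end{proposition}

\begin{proof}
Let $S(R)=\sup_{\omega\ge R}f$, which is finite by Proposition \ref{IRup}. For $R\ge R_0$ let $\zeta$ be a cutoff equal to $1$ on $[R,2R]$ and supported in $[R/2,3R]$, with $0\le\zeta\le1$ and $|\zeta'|\lesssim1/R$. Put $u=\zeta f$.

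On the support of $\zeta$ we have $\varphi=0$, so Lemma \ref{split} gives $-\mathcal Af\le G^\sharp\lesssim\tau(R)S(R/4)$ there. Using also $\int|y|\,d\beta\lesssim\tau(R)R$, we obtain on all of $\R$
\[
-\mathcal Au=-\zeta\mathcal Af-\int\big(\zeta(\omega+y)-\zeta(\omega)\big)f(\omega+y)\,d\beta(y)\le C\tau(R)S(R/4).
\]
We insert this in Duhamel's formula $u=p_t*u-\int_0^tp_s*\mathcal Au\,ds$, with $t=\delta/\tau(R)$. By \eqref{tails}, $\|u\|_{L^1}\lesssim RF(R)$. Lemma \ref{heat} therefore gives
\[
\sup_{[R,2R]}f\le C_\delta F(R)+C\delta\,S(R/4).
\]
Fix an absolute $\delta$ with $C\delta\le\frac1{32}$, and apply this at all the scales $2^jR$, $j\ge0$. Since $F$ is decreasing and $F(R/4)\le16F(R)$ for large $R$,
\[
\frac{S(R)}{F(R)}\le C_\delta+\frac12\,\frac{S(R/4)}{F(R/4)}\qquad\text{for }R\ge R_0 .
\]
Iteration gives $\limsup_{R\to\infty}S(R)/F(R)\le2C_\delta$.
\end{proof}

\subsection{Conclusion of the proof}

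\begin{proof}[Proof of Theorem \ref{thmlaws}]
Continuity, positivity and the law at low frequencies are contained in Propositions \ref{IRlow} and \ref{IRup}. The upper bound at high frequencies is Proposition \ref{UVup}.

For large $R$ we thus have $f\lesssim F(R)$ on $[R/L_0,L_0R]$. By \eqref{window}, the integral of $f$ over this interval is $\gtrsim RF(R)$. Hence $f\gtrsim F(R)$ on a subset of it of measure $\gtrsim R$. Proposition \ref{lower}, with an absolute $L$, gives $f\gtrsim F(R)$ on $[R,2R]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n(v)=f(|v|^2)$ we have $\int_{|v|\le r}n\,dv=2\pi M(r^2)$. The radial solutions of \eqref{steady} with finite collision frequency are therefore exactly the cascades of Definition \ref{defcascade}. Part (ii) is Theorem \ref{thmlaws}. Part (i) follows from Theorems \ref{thmexist} and \ref{thmlaws}. The terms of \eqref{collision} converge absolutely at every $v\ne0$ because $G[f]$ and $I$ are finite at every point.
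\end{proof}

\end{document}
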